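\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\mathrm H}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Absolutely Pisot normal numbers of small discrepancy]{Computable Absolutely Pisot Normal Numbers\\ with Discrepancy $(\log N)^{3/2+o(1)}/N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a computable real number whose discrepancy is $O((\log N)^{3/2}(\log\log N)^6/N)$ in every Pisot base, and in particular in every integer base. We also show that $3/2$ is the exponent at which the Hausdorff dimension of the set of such numbers jumps from $0$ to $1$.
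\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the speed at which one real number can become normal to many bases at once. We show how to keep the discrepancy of a Markov chain small by biasing some of its words (Section~\ref{sec:markov}). We use this to compute a number of small discrepancy in all Pisot bases (Section~\ref{sec:pisot}). A lower estimate with the same exponent follows in Section~\ref{sec:lower}.

\subsection{Normality to a single base}
For $\beta>1$ let $T_\beta x=\beta x\bmod 1$ on $[0,1)$. This map has a unique absolutely continuous invariant probability measure $\mu_\beta$ \cite{Renyi,Parry}, which is Lebesgue measure if $\beta$ is an integer. The \emph{discrepancy} of $x$ in base $\beta$ is
\[
D_N(x,\beta)=\sup_{0\le y\le1}\Big|\frac1N\#\{0\le n<N: T_\beta^nx<y\}-\mu_\beta[0,y)\Big|,
\]
and $x$ is \emph{normal to base $\beta$} if $D_N(x,\beta)\to0$.

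\subsection{Discrepancy of normal numbers}
Let $b\ge2$ be an integer. For almost all $x$, $D_N(x,b)$ obeys a law of the iterated logarithm \cite{Philipp}. For every $x$ it is $\gg(\log N)/N$ infinitely often, by Schmidt's theorem \cite{Schmidt}. Korobov asked for the smallest possible order. Levin \cite{Levin99} constructed, for each $b$, a number depending on $b$ with discrepancy $O((\log N)^2/N)$. This order is exact for his binary number \cite{HL}.

\subsection{Absolute normality and order of convergence}
The known bounds are much weaker when one number has to serve all integer bases. Levin \cite{Levin79} obtained $O(N^{-1/2}(\log N)^3)$. The best bound we know in the literature is $O(N^{-1/2})$, due to Aistleitner, Becher, Scheerer and Slaman \cite{ABSS}. They describe this order as a barrier for probabilistic constructions, and they record Bugeaud's question whether the best order for one base can be reached in all bases at once. Fast algorithms for absolutely normal numbers are given in \cite{BHS,LM}.

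\subsection{Normality to non-integer bases}
A \emph{Pisot number} is an algebraic integer $\beta>1$ whose other conjugates have modulus less than $1$. The integers $b\ge2$ are included. Madritsch, Scheerer and Tichy \cite[Theorem 3.6]{MST} computed a number that is normal to all Pisot bases, without a bound on its discrepancy. We prove the following.

\begin{Thm}\label{thm:main}
There is a computable $x\in[0,1)$ such that, for every Pisot number $\beta$,
\begin{equation}\label{eq:main}
D_N(x,\beta)=O_\beta\left(\frac{(\log N)^{3/2}(\log\log N)^6}{N}\right).
\end{equation}
\end{Thm}

Thus a single number improves on Levin's one-base bound in all bases simultaneously. The exponent $3/2$ is sharp in the following sense.

\begin{Thm}\label{thm:dim}
\textup{(a)} The set of $x$ satisfying \eqref{eq:main} for all Pisot numbers $\beta$ has Hausdorff dimension $1$.

\textup{(b)} The set of $x$ with $D_N(x,2)=O((\log N)^{3/2}(\log\log N)^{-8}/N)$ has Hausdorff dimension $0$.
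\end{Thm}

So the numbers with discrepancy $O_\beta((\log N)^a/N)$ in all Pisot bases form a set of dimension $1$ for $a>3/2$, and of dimension $0$ for $a<3/2$. We do not decide whether this set is empty for $1\le a\le 3/2$, and the questions of Korobov and Bugeaud remain open. Our algorithm is an exhaustive search, and we make no claim about its running time.

As in \cite{BHS,MST,ABSS}, we construct nested intervals. The bases take turns in biasing a short word of digits, so as to cancel the errors they have accumulated. Feedback through Haar functions was used for independent points in \cite{DFGR,BJSS}, and linear feedback in \cite{ALS,EJJ}. Here consecutive points share almost all their digits, and we use a product of biases acting on separated time scales. To show that a bias in one base is invisible in the others, we combine Barge's theorem \cite{Barge} with overlap coincidences, as in \cite{Solomyak}, and with Pisot's classical recurrence argument. Theorem~\ref{thm:dim}(b) combines an entropy estimate with Schmidt's oscillation method \cite{Schmidt}. The exponent $3/2$ is the one suggested by the small ball estimate for the Brownian sheet \cite{Talagrand}.

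\subsection{Notation}
We write $\lambda$ for Lebesgue measure, $\nu(F)$ for $\int F\,d\nu$, and $\|y\|$ for the distance from $y$ to $\mathbb Z$. The letter $c$ denotes small positive constants.

In Section~\ref{sec:markov} there is a large parameter $K$, and $X\preceq Y$ means $X\le K^{O(1)}Y$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-K\psi(K)}$, where $\psi(K)\to\infty$ uniformly in all other parameters. An intersection of $e^{O(K)}$ such events again holds w.o.p. We use this without comment.

\section{Discrepancy of a Controlled Markov Chain}\label{sec:markov}

\subsection{Preliminaries}
Fix a finite primitive directed multigraph with linearly ordered edges, and a stationary Markov random walk on it, with law $\nu$. \emph{Words} are finite paths of edges. We assume that $\nu(w)\asymp B^{-|w|}$ for all words $w$, where $B>1$ and $|w|$ is the length of $w$.

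A \emph{cylinder of length $k$} is the event that $k$ given consecutive positions carry a given word. Conditionally on everything to its left, or on everything to its right, it has probability $O(B^{-k})$. The walk mixes exponentially fast.

Let $E_{i,j}$ be conditional expectation given the edges $i,\dots,j$. For $i=j+1$ we condition on the vertex between the edges $j$ and $j+1$. By the Markov property,
\[
P_1=I-E_{1,0},\qquad P_k=I-E_{1,k-1}-E_{2,k}+E_{2,k-1}\quad(k\ge2)
\]
are orthogonal projections on the functions of words of length $k$. Let $\cH_k$ be the range of $P_k$. An element of $\cH_k$ has conditional mean zero given everything before its last edge. If $k\ge2$, the same holds given everything after its first edge. Hence \emph{elements of these spaces placed at different intervals of positions are orthogonal}.

\begin{Lem}\label{lem:dec}
Let $f$ be the indicator of a lexicographic interval of words of length $K$. There are $h_k\in\cH_k$, $1\le k\le K$, with the following properties.
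\begin{enumerate}
\item[(i)] Along any path, the sums of $f-\nu(f)$ and of $f^*=h_1+\dots+h_K$ over any run of consecutive positions differ by $O(1)$.
\item[(ii)] For each $k$, both $|h_k|$ and $|h_k+\dots+h_K|$ are at most $\sum_{|w|=k}c_w\one_w$, where $c_w\ge0$ and $\sum_{|w|=k}c_w\ll1$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $1\le i<k\le K+1$ put $R_{i,k}=(E_{i,K}-E_{i+1,K})(f-E_{1,k-1}f)$. The function $f-E_{1,k-1}f$ vanishes unless the first $k-1$ edges form one of two words. So $R_{i,k}=O(B^{-i})$, and it vanishes unless the edges $i+1,\dots,k-1$ form one of two words. Moreover $R_{i,K+1}=0$, and
\[
R_{i,k}-R_{i,k+1}=(E_{i,k}-E_{i+1,k}-E_{i,k-1}+E_{i+1,k-1})f
\]
is an element of $\cH_{k-i+1}$ placed at the positions $i,\dots,k$. For $j\ge2$ let $h_j$ be the sum of these differences with $k-i+1=j$, each shifted to start at position $1$. Then $h_j+\dots+h_K$ is the sum over $i$ of the shifted $R_{i,i+j-1}$. This gives (ii) for $j\ge2$.

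We have $f-\nu(f)=\sum_{i<K}R_{i,i+1}+\sum_{i\le K}\varphi_i$, where $\varphi_i=(E_{i,i}-E_{i+1,i})f$ for $i<K$ and $\varphi_K=E_{K,K}f-\nu(f)$. Each $\varphi_i$ is a function of the $i$-th edge with mean zero. It is $O(e^{-ci})$, by mixing and because $\nu(|f-E_{1,\lfloor i/2\rfloor}f|)\ll B^{-i/2}$. Shifting all terms to position $1$ therefore changes sums over consecutive positions by $O(\sum_i ie^{-ci})=O(1)$.

The shifted $\varphi_i$ add up to a bounded function of one edge with mean zero. By the Poisson equation of the walk, this is a bounded $h_1\in\cH_1$ plus a bounded coboundary.
\end{proof}

Let $3K\le L\ll K$, and let $\Omega$ be the set of words of length $L+K$. Write $\omega[p,k]$ for the subword of length $k$ starting at position $p$. For a function $h$ of words of length $k\le K$, and for $|w|=k$, put
\[
Sh(\omega)=\sum_{p=1}^Lh(\omega[p,k]),\qquad n_w=S\one_w,\qquad Y_w=n_w-L\nu(w).
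\]
Set
\[
s=4\lceil(\log K)^{21/20}\rceil,\qquad \eta=B^{-s/20},
\]
so that $\eta$ is smaller than any fixed power of $1/K$. The integers $1\le k\le K$ are called \emph{levels}. A level is \emph{low} if $k\le s$, and \emph{high} otherwise. Put $y_k=\sqrt K$ for low $k$ and $y_k=1$ for high $k$. Define
\begin{gather*}
\Phi_w=n_w+Y_w^2\exp\big(|Y_w|/(s^3y_{|w|})\big),\\
U=\max_{|w|\le s}e^{|Y_w|/(s\sqrt K)}+\sum_{s<|w|\le K}B^{|w|}e^{c_0n_w}\one_{\{n_w\ge2\}}.
\end{gather*}

\begin{Lem}\label{lem:U}
If $c_0>0$ is a small constant, then $\nu(U)\preceq1$. For $|w|=k\le K$,
\[
\nu(n_w+3Y_w^2)\ll KB^{-k},\qquad \Phi_w\le n_w+3Y_w^2+B^{-k-2s}U .
\]
\end{Lem}

\begin{proof}
Occurrences of $w$ at distance $r$ have covariance $O(B^{-k}e^{-cr})$. This gives the bound for $\nu(n_w+3Y_w^2)$.

If we reveal the edges from left to right, the Doob martingale of $n_w$ has increments $O(\sum_re^{-cr})=O(1)$. By Azuma's inequality, $\nu(e^{|Y_w|/\sqrt K})\ll1$. So the first term of $U$ has $s$-th moment $O(B^s)$, and hence mean $O(1)$.

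Let $k$ be high. Given the edges up to any position, the number $n$ of occurrences of $w$ that end later has mean at most a constant $C$. By iteration $\binom nl$ has mean at most $C^l$, so $e^{c_0n}$ has mean at most $2$. For $p<p'$, the event $\omega[p,k]=\omega[p',k]$ determines $k$ edges from the earlier ones, so it has probability $O(B^{-k})$. Summing over $k$ and over the positions $p,p'$ of the first two occurrences gives $\nu(U)\ll KL^2$.

The last inequality is clear if $|Y_w|\le s^3y_k$. Otherwise, for high $k$, use $n_w\ge Y_w>s^3$ and $U\ge B^ke^{c_0n_w}$. For low $k$, use $U\ge e^u$ with $u=|Y_w|/(s\sqrt K)>s^2$.
\end{proof}

\subsection{The Algorithm}\label{sec:game}

\subsubsection*{Input}
Among the first $L$ positions we fix $2K$ consecutive ones, called \emph{active}. Let $\cA$ consist of the first $K$ of them.

We play the following game, relative to a filtration $(\mathcal F_t)$. At step $t=1,2,\dots$ we name a probability density $\rho_t$ on $(\Omega,\nu)$ which is a function of the active edges. We then receive $\mathcal F_t$-measurable words $\omega_t^1,\dots,\omega_t^{r_t}\in\Omega$, where $1\le r_t\ll1$ is not random. Given $\mathcal F_{t-1}$, the first word has law $\rho_t\nu$, and each of the others has law $\nu$. \emph{Nothing is assumed about their joint law.}

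We write $\E_t$ for conditional expectation given $\mathcal F_t$, and put
\[
N_t(h)=\sum_iSh(\omega_t^i),\qquad \xi_t(h)=N_t(h)-\E_{t-1}N_t(h),
\]
with $\xi_t=0$ for $t\le0$. Implied constants may depend on the walk and on the bounds for $L/K$ and $r_t$.

\subsubsection*{Notation}
Let $\bar U$ be the conditional expectation of $U$ given the active edges. A word $\omega$ is \emph{$k$-regular} if $\bar U(\omega)\le B^{k+s}$. For high $k$, each word of length $k$ then starts at only $O(s)$ positions $p\in\cA$ of $\omega$.

Let $W_k$ be the least power of two with $W_k\ge s^7y_k^2B^k$. A \emph{$k$-window} is a set of times $Q=(iW_k,(i+1)W_k]\cap\mathbb Z$. We put $Q^-=Q-2W_k$. The errors of level $k$ made during $Q^-$ will be cancelled during $Q$.

We divide the levels into $2s$ \emph{groups}. Each low level is a group by itself, and the high levels are grouped by their residue modulo $s$. Put $m=2s+1$.

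A linear functional $e$ on $\cH_k$ is represented by the element $\hat e(w)=e(P_k\one_w)/\nu(w)$ of $\cH_k$. Define
\[
\Lambda_ke(\omega)=\frac1{KW_k}\sum_{p\in\cA}\hat e(\omega[p,k]).
\]
This function has mean zero. By orthogonality, for $h\in\cH_j$,
\begin{equation}\label{eq:act}
\nu(\Lambda_ke\cdot Sh)=\begin{cases}e(h)/W_k&\text{if }j=k,\\0&\text{if }j\ne k.\end{cases}
\end{equation}
Let
\[
\kappa_{\tau,k}(\omega)=-m\Lambda_k\xi_\tau(\omega)=\sum_{p\in\cA}\gamma_\tau(\omega[p,k]),\qquad \gamma_\tau(w)=-\frac{m\,\xi_\tau(P_k\one_w)}{KW_k\nu(w)}.
\]
The number $\gamma_\tau(w)$ is a linear combination of the $O(1)$ numbers $\xi_\tau(\one_{w'})$ for which $w'$ differs from $w$ at most in its first and last edge. The coefficients are $O(a_k)$, where $a_k=1/(s^6y_k^2K)$. Hence $\sum_{|w|=k}|\gamma_\tau(w)|\ll a_kK$, and
\begin{equation}\label{eq:jump}
\sum_{p\in\cA}|\gamma_\tau(\omega[p,k])|\ll s^{-5}\qquad\text{for $k$-regular $\omega$.}
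\end{equation}

\subsubsection*{Step $t$}
For each level $k$ let $Q=Q_k(t)$ be the $k$-window containing $t$, and put
\[
G^0_{t,k}(\omega)=\sum_{\tau\in Q^-}\kappa_{\tau,k}(\omega).
\]
If $\omega$ is $k$-regular, let $G_{t,k}(\omega)$ be the same sum, stopped as soon as its modulus exceeds $1/4$. Otherwise let $G_{t,k}(\omega)=0$. By \eqref{eq:jump}, $|G_{t,k}|\le1/2$. For a group $g$, which we suppress in the notation, put
\[
\Pi_{t,j}=\prod_{k\in g,\ k>j}(1+G_{t,k}),\qquad \Pi_t=\Pi_{t,0}.
\]
For an initial segment $Q'$ of a $k$-window $Q$, the deviation from the intended effect is the functional
\[
e_{Q'}(h)=\sum_{u\in Q'}\sum_g\nu(\Pi_u\,Sh)+m\frac{|Q'|}{W_k}\sum_{\tau\in Q^-}\xi_\tau(h),\qquad h\in\cH_k .
\]
We correct it in the next window, by setting
\[
H_t=\sum_g(1-\nu(\Pi_t))-\sum_k\Lambda_ke_{Q_k(t)-W_k},\qquad
\rho_t^*=\frac1m\Big(\sum_g\Pi_t+1+H_t\Big).
\]
Note that $\nu(\rho_t^*)=1$.

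\subsubsection*{Output}
We test whether $|H_u|\le1$ for all $1\le u\le t$, and whether
\begin{equation}\label{eq:test}
\sum_{u\in Q,\ 1\le u\le t}\nu(\rho_u^*\Phi_w)\le s^8y_k^2K
\end{equation}
for all levels $k$, all $k$-windows $Q$ and all $|w|=k$. If so, we name $\rho_t=\rho_t^*$. Otherwise we name $\rho_t=1$.

\subsection{Speed of convergence}
We always have
\begin{equation}\label{eq:rho}
0\le\rho_t\le1+\frac1m\sum_g\Pi_t\le e^{O(K/s)}.
\end{equation}
By \eqref{eq:test} and Lemma~\ref{lem:U}, we also always have, for a $k$-window $Q$ and $|w|=k$,
\begin{equation}\label{eq:mom}
\sum_{\tau\in Q}\sum_i\E_{\tau-1}\Phi_w(\omega_\tau^i)\ll s^8y_k^2K .
\end{equation}
Together with the description of $\gamma_\tau$ above, this gives
\begin{equation}\label{eq:gamma}
\sum_{|w|=k}|\gamma_\tau(w)|\preceq1,\qquad \sum_{\tau\in Q}\E_{\tau-1}|\gamma_\tau(w)|\preceq1 .
\end{equation}

We use two martingale estimates. The first is Freedman's inequality \cite{Freedman}. A martingale with increments at most $b$ in modulus and total conditional variance at most $V$ deviates by $x$ with probability at most $2\exp(-x^2/(2V+2bx))$. So for martingale differences with $|X_\tau|\le b$ and $\sum\E_{\tau-1}|X_\tau|\le v$,
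\begin{equation}\label{eq:freedman}
\Big|\sum X_\tau\Big|\preceq\sqrt{bv}+b\qquad\text{w.o.p.}
\end{equation}

For the second, let $|\theta|\le1/(s^4y_k)$. Suppose that $k$ is high and $|F|\le\sum_{|w|=k}c_w\one_w$ with $\sum c_w\ll1$, or that $k$ is any level and $F=\one_w$ for one word of length $k$, with $c_w=1$. Then
\begin{equation}\label{eq:mgf}
\log\E_{\tau-1}e^{\theta\xi_\tau(F)}\ll\theta^2\sum_wc_w\sum_i\E_{\tau-1}\Phi_w(\omega_\tau^i).
\end{equation}
Indeed, $n_w\le2|Y_w|$ for high $k$. So in both cases $\xi_\tau(F)=Z-\E_{\tau-1}Z$ for some $Z$ with $|Z|\le2\sum_{i,w}c_w|Y_w(\omega^i_\tau)|$. The left side of \eqref{eq:mgf} is at most $\theta^2\E_{\tau-1}Z^2e^{|\theta Z|}$, and $z^2e^{|\theta z|}$ is convex in $z$.

\begin{Lem}\label{lem:noise}
Let $Q'$ be an initial segment of a $k$-window, and let $|w|=k$. Then w.o.p.
\[
\Big|\sum_{\tau\in Q'}\xi_\tau(\one_w)\Big|\le s^{9/2}y_kK,\qquad \Big|\sum_{\tau\in Q'}\gamma_\tau(w)\Big|\ll\frac1{s^{3/2}y_k}.
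\]
\end{Lem}

\begin{proof}
Take $\theta=\pm1/(s^4y_k)$. By \eqref{eq:mom}, the right sides of \eqref{eq:mgf} add up to $O(K)$. So the first bound fails with probability at most $2\exp(O(K)-\sqrt sK)$. The second follows from the first.
\end{proof}

The next lemma says that the biases of high level hardly affect events of large measure.

\begin{Lem}\label{lem:space}
Fix a group, a time $t$, an integer $j\ge0$ and a non-random $F:\Omega\to[0,1]$. Then w.o.p.
\[
\big|\sqrt{\nu(\Pi_{t,j}F)}-\sqrt{\nu(F)}\big|\preceq B^{-j/2}.
\]
If $j$ belongs to the group, the right side may be replaced by $B^{-(j+s)/2}$.
\end{Lem}

\begin{proof}
We insert the factors from the highest level downwards. Let $k$ be in the group, $Q=Q_k(t)$ and $\Pi=\Pi_{t,k}$. The higher levels of the group have windows of length at least $2W_k$, so $\Pi$ is known before $Q^-$ begins. Suppose that
\begin{equation}\label{eq:ind}
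\nu(\Pi\one_A)\le2\nu(A)\quad\text{for all cylinders $A$ of length $k$.}
\end{equation}
The number $\nu(\Pi G_{t,k}F)$ is a sum of martingale differences indexed by $\tau\in Q^-$. The term with index $\tau$ has modulus at most $\sum_w|\gamma_\tau(w)|\,\nu(\Pi Fn_w)$. Here $\nu(\Pi Fn_w)\preceq B^{-k}$ and $\sum_w\nu(\Pi Fn_w)=L\nu(\Pi F)$. By \eqref{eq:gamma} and \eqref{eq:freedman}, w.o.p.
\[
|\nu(\Pi G_{t,k}F)|\preceq\sqrt{B^{-k}\nu(\Pi F)}+B^{-k}.
\]
So the factor $1+G_{t,k}$ changes $\sqrt{\nu(\Pi F)}$ by at most $K^CB^{-k/2}$, with a fixed $C$. These changes form a geometric series.

We run this argument for $F$ and for all indicators of cylinders together. Condition \eqref{eq:ind} is trivial at the top level. It passes from $k$ to $k-s$, since $K^CB^{-k/2}=o(B^{-(k-s)/2})$. This proves the first claim. The second holds because $\Pi_{t,j}=\Pi_{t,j+s-1}$ for $j$ in the group.
\end{proof}

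The biases of lower level average out in time.

\begin{Lem}\label{lem:time}
Fix a group and an initial segment $Q'$ of a $k$-window $Q$. Then w.o.p., at every point of $\Omega$,
\begin{equation}\label{eq:time}
\Big|\sum_{t\in Q'}(\Pi_t-\Pi_{t,k-s/2})\Big|\le\eta\sum_{t\in Q}\Pi_{t,k-s/2}.
\end{equation}
For non-random $F:\Omega\to[0,1]$, w.o.p.
\begin{equation}\label{eq:avg}
\sum_{t\in Q}\nu(\Pi_tF)\le2\sum_{t\in Q}\nu(\Pi_{t,k-s/2}F)\ll W_k\big(\nu(F)+\eta B^{-k}\big).
\end{equation}
\end{Lem}

\begin{proof}
Let $j\le k-s/2$ be in the group. Let $W$ be the minimum of $W_k$ and the $W_{j'}$ with $j'>j$ in the group. Then $W_j/W\preceq B^{-s/2}$. Cut $Q$ into pieces of length $W$. On each piece, $\Pi_{t,j}$ does not depend on $t$.

For fixed $\omega$, the values of $G_{t,j}(\omega)$ on consecutive $j$-windows are martingale differences bounded by $1/2$. By Azuma's inequality, w.o.p. the sum of $G_{t,j}(\omega)$ over any initial part of a piece has modulus at most $K\sqrt{W_jW}\le\eta^2W$. Therefore
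\[
\Big|\sum_{t\in Q'}(\Pi_{t,j-1}-\Pi_{t,j})\Big|\le\eta^2\sum_{t\in Q}\Pi_{t,j}.
\]
The case $Q'=Q$ shows inductively that the sum on the right is at most $(1+\eta^2)^K\sum_{t\in Q}\Pi_{t,k-s/2}$. Summing over $j$ gives \eqref{eq:time}.

Finally $\Pi_{t,k-s/2}\le\frac32\Pi_{t,k+s/2}$, so \eqref{eq:avg} follows from Lemma~\ref{lem:space}.
\end{proof}

Next we show that stopping the sums has almost no effect.

\begin{Lem}\label{lem:lin}
Let $j$ be a level of the group, and let $A$ be a cylinder of length at most $j+s/2$. Then w.o.p.
\[
\big|\nu(G_{t,j}\Pi_{t,j}\one_A)-\nu(G^0_{t,j}\one_A)\big|\preceq\eta\,\nu(A).
\]
\end{Lem}

\begin{proof}
By subdividing $A$, we may assume that its length is exactly $j+s/2$. Put $Q=Q_j(t)$, $\mu_0=\one_A\nu/\nu(A)$ and $\mu=\Pi_{t,j}\mu_0$. The words that are not $j$-regular have $\nu$-measure $\preceq B^{-j-s}$. By Lemma~\ref{lem:space}, their $\mu$-measure is $\preceq B^{-s/2}$, and $\mu(\Omega)\le2$. By Lemma~\ref{lem:noise}, $|G^0_{t,j}|\preceq1$. It therefore suffices to prove that
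\begin{enumerate}
\item[(a)] $|\mu(G^0_{t,j})-\mu_0(G^0_{t,j})|\preceq\eta$;
\item[(b)] the regular words for which the sum is stopped have $\mu$-measure $\preceq\eta$.
\end{enumerate}

Let $j$ be low. Then $\mu=\mu_0$, which gives (a). By Lemma~\ref{lem:noise}, each partial sum has the form $\sum_{p\in\cA}h(\omega[p,j])$ with $h\in\cH_j$ and $|h|\ll s^{-3/2}K^{-1/2}$. Under $\nu$ this is a martingale in $p$. By Azuma's inequality the stopped words have $\nu$-measure at most $2W_je^{-cs^3}\le\eta\nu(A)$, which gives (b).

Now let $j$ be high. Call $p\in\cA$ \emph{far} if at least $s/4$ of the positions $p,\dots,p+j-1$ lie outside the positions of $A$, and \emph{near} otherwise. At most $s$ positions are near.

Let $A'=A\cap\{\omega[p,j]=w\}$. For near $p$, this set is empty or a cylinder of length less than $j+3s/4$. For far $p$ we have $\mu_0(A')\ll B^{-s/4}=\eta^5$. So Lemma~\ref{lem:space} gives
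\begin{equation}\label{eq:nearfar}
\mu(A')=(1+O(\eta))\mu_0(A')\quad(p\text{ near}),\qquad \mu(A')\preceq\eta^5\quad(p\text{ far}).
\end{equation}
The measure $\mu$ is known before $Q^-$ begins. We may therefore assume \eqref{eq:nearfar} and $\mu(\Omega)\le2$ when we apply \eqref{eq:freedman} on $Q^-$.

Put $X_\tau(\omega)=\sum_{p\text{ far}}\gamma_\tau(\omega[p,j])$. By \eqref{eq:gamma},
\begin{equation}\label{eq:far}
\mu(|X_\tau|)\preceq\eta^5,\qquad\sum_{\tau\in Q^-}\E_{\tau-1}\mu(|X_\tau|)\preceq1,
\end{equation}
and the same holds for $\mu_0$. By \eqref{eq:freedman}, the far positions contribute $\preceq\eta^{5/2}$ to (a). The near positions contribute $O(\eta)$, by \eqref{eq:nearfar} and Lemma~\ref{lem:noise}. This proves (a).

We turn to (b). By Lemma~\ref{lem:noise}, the near positions contribute $O(s^{-1/2})$ to each partial sum. So if $\omega$ is stopped, some partial sum of the $X_\tau(\omega)$ has modulus at least $1/8$.

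Fix a regular $\omega$. Then $X_\tau(\omega)=\xi_\tau(h)$ for a non-random $h\in\cH_j$. Since each word starts at only $O(s)$ positions of $\cA$, we have $|h|\ll sa_j$ and $\nu(h^2)\ll a_j^2sKB^{-j}$. Thus $|Sh|\le1$, and by orthogonality $\nu((Sh)^2)=L\nu(h^2)\ll s^{-11}B^{-j}$. Now \eqref{eq:rho} and \eqref{eq:avg} give, w.o.p.,
\begin{equation}\label{eq:qv}
\sum_{\tau\in Q^-}\E_{\tau-1}X_\tau(\omega)^2\ll s^{-4}.
\end{equation}
For $\theta=\pm s^2$ consider the positive martingale
\[
M_\tau(\omega)=\prod_{u\in Q^-,\,u\le\tau}\frac{e^{\theta X_u(\omega)}}{\E_{u-1}e^{\theta X_u(\omega)}},
\]
frozen once it exceeds $1/\eta$. We have $|\theta X_u|\le1$ by \eqref{eq:jump}, so the product of the denominators is $O(1)$ by \eqref{eq:qv}. Since $\eta e^{s^2/8}\to\infty$, for each stopped $\omega$ one of the two martingales exceeds $1/\eta$.

The increments of $M_\tau$ are $O(\eta^{-1}s^2(|X_\tau|+\E_{\tau-1}|X_\tau|))$. Integrate $M_\tau$ over the regular words with respect to $\mu$. By \eqref{eq:far}, the resulting martingale satisfies \eqref{eq:freedman} with $b\preceq\eta^4$ and $v\preceq\eta^{-1}$. Its initial value is at most $2$, so w.o.p. its final value is at most $3$. Markov's inequality gives (b).
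\end{proof}

\begin{Prop}\label{prop:game}
The algorithm names densities $\rho_t\le e^{o(K)}$. W.o.p., for all $n\le B^K$ and all $f$ as in Lemma~\ref{lem:dec},
\[
\Big|\sum_{t\le n}N_t(f^*)\Big|\ll s^{11/2}K^{3/2}=o\big(K^{3/2}(\log K)^6\big).
\]
\end{Prop}

\begin{proof}
The first claim is \eqref{eq:rho}.

\emph{The tests are passed.} Let $Q'$ be an initial segment of a $k$-window, and let $A$ be a cylinder of length $k$. We have $\Pi_{t,i}=1+\sum_{j\in g,\,j>i}G_{t,j}\Pi_{t,j}$ and $W_k\nu(A)\preceq1$. So Lemmas~\ref{lem:time} and~\ref{lem:lin} give
\[
\Big|\sum_{t\in Q'}\nu\Big(\Big(\Pi_t-1-\sum_{j\in g,\ j>k-s/2}G^0_{t,j}\Big)\one_A\Big)\Big|\preceq\eta .
\]
We sum over the groups, write $Sh$ as a combination of such $\one_A$, and use \eqref{eq:act}. This yields
\begin{equation}\label{eq:err}
|e_{Q'}(h)|\preceq\eta\sum_{|w|=k}|h(w)|\qquad(h\in\cH_k).
\end{equation}
Hence $|\Lambda_ke_Q|\preceq\eta$. Lemma~\ref{lem:lin} also gives $|\nu(\Pi_t)-1|\preceq\eta$, because $\nu(G^0_{t,j})=0$. Thus $|H_t|\le1$.

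For $0\le j\le K$ let $A_j=\{\bar U>B^{j+s}\}$. On $A_j$ we have $\Pi_t=\Pi_{t,j}$, so $\nu(\Pi_t\one_{A_j})\preceq B^{-j}$ by Lemma~\ref{lem:space}. On $A_K$ we have $\Pi_t=1$. As $\Pi_t$ depends only on the active edges,
\[
\nu(\Pi_tU)=\nu(\Pi_t\bar U)\le B^s\nu(\Pi_t)+\sum_{j<K}B^{j+1+s}\nu(\Pi_t\one_{A_j})+\nu(\bar U)\preceq B^s.
\]
Now apply Lemma~\ref{lem:U}, and \eqref{eq:avg} with $F=(n_w+3Y_w^2)/(4L^2)$. We get $\sum_{t\in Q}\nu(\Pi_t\Phi_w)\ll s^7y_k^2K$, which implies \eqref{eq:test}. So w.o.p. $\rho_t=\rho_t^*$ for all $t\le B^K$.

\emph{Old errors are cancelled.} For $h\in\cH_k$, and $Q'\subset[1,B^K]$ an initial segment of the $k$-window $Q$, it follows that
\[
\sum_{t\in Q'}\E_{t-1}N_t(h)=-\frac{|Q'|}{W_k}\sum_{\tau\in Q^-}\xi_\tau(h)+\frac1m\Big(e_{Q'}(h)-\frac{|Q'|}{W_k}e_{Q-W_k}(h)\Big).
\]
The last terms telescope over complete windows. By \eqref{eq:err} and Lemma~\ref{lem:dec}(ii),
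\[
\sum_{t\le n}N_t(h_k)=\sum_{\tau\le n}b_k(\tau)\xi_\tau(h_k)+O(1/K),
\]
where $b_k(\tau)=1-|Q\cap[1,n]|/W_k$ for $\tau\in Q^-$. These weights are not random, lie in $[0,1]$, and are constant on $k$-windows. They equal $1$ if $n-\tau\le W_k$, and $0$ if $n-\tau\ge3W_k$.

\emph{Recent errors are small.} By Lemma~\ref{lem:noise}, each of the $s$ low levels contributes $O(s^{9/2}K^{3/2})$.

The high levels contribute $\sum_\tau\xi_\tau(F_\tau)$, where $F_\tau=\sum_{k>s}b_k(\tau)h_k$. Let $k(\tau)$ be the least high level with $3W_k>n-\tau$. The weight $b_k(\tau)$ is $0$ for high $k<k(\tau)$, and it is $1$ for $k\ge k(\tau)+O(1)$. By Lemma~\ref{lem:dec}(ii), $|F_\tau|\le\sum_{|w|=k(\tau)}c_w\one_w$, where $\sum c_w\ll1$ and the $c_w$ depend only on $f$ and $k(\tau)$.

The times with $k(\tau)=k$ lie in at most four $k$-windows. For $\theta=\pm1/(s^4\sqrt K)$, \eqref{eq:mgf} and \eqref{eq:mom} therefore give
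\[
\sum_{\tau\le n}\log\E_{\tau-1}e^{\theta\xi_\tau(F_\tau)}\ll\theta^2\cdot K\cdot s^8K=K .
\]
Hence w.o.p. $|\sum_\tau\xi_\tau(F_\tau)|\le s^{9/2}K^{3/2}$.
\end{proof}

\section{Absolutely Pisot Normal Numbers}\label{sec:pisot}

\subsection{$\beta$-expansions to several bases}
Let $\beta$ be Pisot. A \emph{$\beta$-adic interval of order $n$} is a maximal interval on which the first $n$ digits are constant. It is half-open, and $T_\beta^n$ maps it with slope $\beta^n$ onto an interval $[0,e)$.

Let $a$ be one of its endpoints. Then $\beta^na$ is a polynomial in $\beta$ with bounded integer coefficients, so its other conjugates are bounded independently of $n$. Recall that a number field contains only finitely many algebraic integers whose conjugates are all bounded by a given constant.

Fix a finite set $\cB$ of Pisot numbers. Implied constants may now depend on $\cB$. Divide $\cB$ into \emph{classes} of multiplicatively dependent numbers. For each class choose a common power $B=\beta^{q_\beta}$ of its members. Then $\mathbb Q(\beta)=\mathbb Q(B)$, since $\beta$ is its only conjugate outside the unit disc.

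A \emph{cell of order $n$} of the class is a non-empty intersection $C$ of $\beta$-adic intervals of order $nq_\beta$, one for each $\beta$ in the class. Its \emph{type} is the tuple of intervals $(T_\beta^{nq_\beta}C)_\beta$. Their endpoints are algebraic integers in $[0,1]$ with bounded conjugates. So there are finitely many types, and $\lambda(C)\asymp B^{-n}$.

The type of $C$ determines how $C$ splits into cells of order $n+1$, and it determines their types. We obtain a finite graph whose vertices are the types and whose edges are the subcells, ordered from left to right. Each $x$ defines a path in this graph. We say that its $n$-th edge has \emph{depth} $n\log B$. For $x$ uniform in a cell, the subsequent edges form a Markov random walk, in which paths of length $k$ have probability $\asymp B^{-k}$. After replacing $B$ by a power, we may assume that all closed strongly connected components of the graph are primitive.

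Every interval $J\subset[0,1)$ contains a cell of comparable length whose type lies in a closed component. Applying this to each class in turn, we find an interval $J'\subset J$ with $\lambda(J')\gg\lambda(J)$ that lies in such a cell for every class. Put $d_0=-\log\lambda(J')$. For each class, let $\nu$ be the stationary law on the component so selected. It satisfies the assumptions of Section~\ref{sec:markov}, and only finitely many such laws occur.

Let $|F|\le1$ depend on edges of one class of depth at least $d$. Let $I\subset J'$ be an interval, and let $0\le r\le d-d_0$. Cutting $I$ into cells of length $\asymp e^{r-d}$ and two remainders, we get from mixing that
\begin{equation}\label{eq:mix}
\Big|\int_I(F-\nu(F))\,d\lambda\Big|\ll e^{-cr}\lambda(I)+e^{r-d}.
\end{equation}

\subsection{Preliminaries}
We use the strong form of weak finiteness proved by Barge \cite{Barge}: \emph{if $\beta$ is Pisot and $z\in\mathbb Z[1/\beta]$ is positive, then the numbers $y$ for which both $y$ and $y+z$ have a finite $\beta$-expansion are dense in $(0,\infty)$.} Note that $\mathbb Z[\beta]\subset\mathbb Z[1/\beta]$.

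\begin{Lem}\label{lem:coin}
Let $\beta\in\cB$, $0\le i\le n$ and $u=\beta^{-i}$, and let $I\subset[0,1)$ be an interval with $\lambda(I)\ge u$. For all $x\in I\cap(I-u)$ outside a set of measure $O(e^{-c(n-i)}\lambda(I))$, the $\beta$-adic interval of order $n$ containing $x+u$ is the translate by $u$ of the one containing $x$.
\end{Lem}

\begin{proof}
An \emph{overlap} of order $l\ge i$ is a non-empty set $C\cap(C'-u)$, where $C$ and $C'$ are $\beta$-adic of order $l$. It is a \emph{coincidence} if $C'=C+u$. The differences between the endpoints of $\beta^lC$ and $\beta^l(C'-u)$ are bounded algebraic integers with bounded conjugates. So this pair of intervals has only finitely many configurations up to translation, independently of $i$ and $l$. The configuration determines how the overlap splits into overlaps of higher order. Coincidences split into coincidences.

On an overlap we have $T_\beta^l(x+u)=T_\beta^lx+z$ with a constant $z\in\mathbb Z[\beta]$. By Barge's theorem, applied to $|z|$ if $z\neq0$, there is an interior point $x$ for which both $x$ and $x+u$ have finite expansions. For large $l'$, the interval $[x,x+\beta^{-l'})$ and its translate by $u$ are then both $\beta$-adic of order $l'$.

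By finiteness, every overlap of order $l$ contains a coincidence of order $l+O(1)$ and of relative measure $\gg1$. We iterate this, starting from the overlaps of order $i$ that meet $I$. These have total length at most $3\lambda(I)$.
\end{proof}

If $u=B^{-i}$ and the conclusion holds at order $nq_\beta$ for every $\beta$ in a class, then $x$ and $x+u$ have the same edges after the $n$-th. We deduce that different classes are almost independent at suitable depths.

\begin{Lem}\label{lem:indep}
There is a constant $C_0$ such that, for all large $D$, every real interval of length $C_0D$ contains a number $d$ with the following property. Let $|F|,|F'|\le1$ be functions of the edges with depths in $[d-D,d+D]$ of two different classes, with stationary laws $\nu,\nu'$. Then, for every interval $I\subset J'$ with $\lambda(I)\ge e^{-d+C_0D}$,
\[
\Big|\int_IFF'\,d\lambda-\nu(F)\nu'(F')\lambda(I)\Big|\le e^{-D}\lambda(I).
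\]
\end{Lem}

\begin{proof}
Put $R=C_0D$. We choose $C_0$ last, and no other constant depends on it. Let $C_1$ be a large constant, and let $\varphi=(F-\nu(F))\one_I$. Let $\mathcal I$ be the set of integers $i$ with
\[
d-R+C_1D\le i\log B\le d-C_1D .
\]
Each of the following functions has squared $L^2$-norm $O(e^{-3D}\lambda(I))$:
\begin{itemize}
\item $\varphi(\cdot+B^{-i})-\varphi$ for $i\in\mathcal I$, by Lemma~\ref{lem:coin} and since $B^{-i}\le e^{-C_1D}\lambda(I)$;
\item $\varphi(\cdot+u)-\varphi$ for $|u|\le e^{-d-C_1D}$, since $\varphi$ is a step function with $O(e^{d+D}\lambda(I))$ jumps;
\item the moving average of $\varphi$ over intervals of length $\frac12e^{-d+C_1D}$, by \eqref{eq:mix} with $r=C_1D/2$.
\end{itemize}
Fix a small $\delta>0$, and put
\[
\Sigma_B(d)=\{\xi\in\mathbb R:\ e^{d-C_1D}\le|\xi|\le e^{d+C_1D},\ \|\xi B^{-i}\|\le\delta\text{ for all }i\in\mathcal I\}.
\]
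We apply Plancherel's theorem to the three estimates, averaging over $u$ in the second. This shows that the integral of $|\hat\varphi|^2$ outside $\Sigma_B(d)$ is $O(Re^{-3D}\lambda(I))$. The same holds for $\varphi'=(F'-\nu'(F'))\one_I$ and the base $B'$ of the second class.

If $\Sigma_B(d)$ and $\Sigma_{B'}(d)$ are disjoint, then $|\int\varphi\varphi'|\ll\sqrt Re^{-3D/2}\lambda(I)$. By \eqref{eq:mix}, $\int\varphi$ and $\int\varphi'$ are $O(e^{-3D}\lambda(I))$, and the claimed inequality follows. Call $d$ \emph{resonant} for the two classes if the two sets meet. It remains to avoid resonance.

Let $\xi\in\Sigma_B(d)$, $i=\max\mathcal I$ and $\zeta=\xi B^{-i}$. Then $1\le|\zeta|\le e^{O(D)}$. Also $\|\zeta B^l\|\le\delta$ for $0\le l\le l_1$, where $B^{l_1}=e^{R-O(D)}$. Let $A_l$ be the integer nearest to $\zeta B^l$. Write the minimal polynomial of $B$ as
\[
\sum_jp_jX^j=(X-B)q(X),\qquad q(X)=\sum_jq_jX^j .
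\]
For $0\le l\le l_1-\deg B$, the integer $\sum_jp_jA_{l+j}$ is $O(\delta)$, hence zero. So the numbers $\alpha_l=\sum_jq_jA_{l+j}$ satisfy $\alpha_{l+1}=B\alpha_l$ in this range. They also satisfy $\alpha_l=q(B)\zeta B^l+O(1)$. Hence
\[
\xi=B^i\alpha\,\big(1+O(e^{-R+O(D)})\big),\qquad \alpha=\alpha_0/q(B)\in\mathbb Q(B),\qquad \hgt(\alpha)\ll D,
\]
where $\hgt$ is the logarithmic Weil height.

Now let $d_1$ and $d_2$ both be resonant. Dividing the four approximations, we find $\alpha\in\mathbb Q(B,B')$ of height $O(D)$ with
\[
\vartheta:=B^aB'^{-a'}\alpha=1+O(e^{-R+O(D)}).
\]
Here $a$ and $a'$ are integers, and both $a\log B$ and $a'\log B'$ equal $d_1-d_2+O(1)$.

We use two standard facts, see \cite[\S1.5]{BG}. If $\vartheta\ne1$, Liouville's inequality $-\log|\vartheta-1|\le O(1+\hgt(\vartheta))$ gives $R\ll D+|d_1-d_2|$. If $\vartheta=1$, then $\hgt(B^aB'^{-a'})\ll D$. Since $B$ and $B'$ are multiplicatively independent, the $S$-unit theorem gives $\hgt(B^aB'^{-a'})\gg|a|+|a'|$, and so $|d_1-d_2|\ll D$. Thus, for a constant $C_2$,
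\[
|d_1-d_2|\le C_2D\qquad\text{or}\qquad|d_1-d_2|\ge(C_0/C_2-1)D.
\]
Take $C_0$ large. Within an interval of length $|\cB|^2C_2D$, the resonant values of each pair of classes then form a set of diameter at most $C_2D$. These sets cannot cover the interval.
\end{proof}

Let $M'\le M/2$ be positive integers. Call $x$ \emph{good} for $(\cB,M',M)$ if
\[
\Big|\sum_{l=n}^{n'}\big(\one_{[0,y)}(T_\beta^lx)-\mu_\beta[0,y)\big)\Big|\le(\log_2M)^{3/2}(\log_2\log_2M)^6
\]
whenever $\beta\in\cB$, $0\le y\le1$ and $2^{M'}\le\beta^n\le\beta^{n'}\le2^M$. An interval is good if all its points are good.

\begin{Prop}\label{prop:stage}
Let $\varepsilon>0$, and let $M$ be large in terms of $\cB$ and $\varepsilon$. Let $J\subset[0,1)$ be a closed dyadic interval of length $2^{-M'}$, where $M'\le M/2$. There is a random point $x\in J$ with two properties.
\begin{enumerate}
\item[(i)] With probability at least $1/2$, the closed dyadic interval of length $2^{-M}$ containing $x$ is good.
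\item[(ii)] $\mathbb P(x\in A)\le M(\lambda(A)/\lambda(J))^{1-\varepsilon}$ for every interval $A\subset J$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Parameters.} Pass to $J'\subset J$ as above. Choose $K\asymp\log M$ with $e^K\ge M^2$ and $B^K\ge M^2$ for every class. Let $L$ be a large even multiple of $K$.

The \emph{words} of a class are the stretches of its edges numbered $jL+1,\dots,(j+1)L+K$. The active positions of a word are those in $(L/2-K,L/2+K]$. We fix $L/K$ so large that, under $\nu$ and given the active edges of one word, any other word has a law within $e^{-K}$ of $\nu$. Distances between laws are in total variation.

Let $\cP(d)$ be the partition of $J'$ by the edges of depth at most $d$ of all classes. Its atoms are intervals of length $O(e^{-d})$, and an interval $I$ meets $O(1+e^d\lambda(I))$ of them.

Let $D\ge3K$ be a large constant multiple of $K$, with $(L+K)\log B\le D/4$ for every class. Suppose that $F'$ is constant on the atoms of $\cP(d)$, that $F$ depends on edges of one class of depth at least $d+D/2$, and that $|F|,|F'|\le1$. Applying \eqref{eq:mix} with $r=D/4$ on each atom, we get
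\begin{equation}\label{eq:sep}
\Big|\int_IF'(F-\nu(F))\,d\lambda\Big|\le e^{-2K}\lambda(I)\qquad\text{if }I\subset J',\ \lambda(I)\ge e^{-d}.
\end{equation}
Finally put $\Delta=(2C_0+8)D$ and $d_t=d_0+t\Delta$.

\emph{Rounds.} We start with $I_0=J'$. In round $t\ge1$ we choose an atom $I_t\subset I_{t-1}$ of $\cP(d_t)$. We call $I_t$ \emph{short} if $\lambda(I_t)<e^{-d_t-D}$.

The classes take turns cyclically. In round $t$, choose a depth
\[
d^*\in[d_{t-1}+\Delta/2,\ d_{t-1}+\Delta/2+C_0D]
\]
as in Lemma~\ref{lem:indep}. Consider the class whose turn it is, and its first edge of depth at least $d^*$. The \emph{biased word} is the word that has this edge among its first $L$ edges. It lies within depth $D/4$ of $d^*$.

A density $\rho\le e^{o(K)}$ on the active edges of the biased word will be supplied below, as a function of the earlier history. If $I_{t-1}$ is not short, we choose $I_t$ with probability proportional to $\int_{I_t}\rho\,d\lambda$. Otherwise we choose it with probability proportional to $\lambda(I_t)$. In the first case \eqref{eq:sep} gives
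\[
\int_{I_{t-1}}\rho\,d\lambda=(1+O(e^{-K}))\lambda(I_{t-1}),
\]
and $I_t$ is short with probability $O(e^{o(K)-D})=O(e^{-K})$.

We stop after the last round $t_1$ with $d_{t_1}+2D\le M\log2$, and take $x$ uniformly in $I_{t_1}$.

\emph{The law of a word.} Assign a word to round $t<t_1$ if its first edge has depth in $(d_{t-1}+2D,d_t+2D]$. It is then constant on the atoms of $\cP(d_t+3D)$, so it is determined by $I_{t+1}$. Condition on the history before round $t$, and suppose that $I_{t-1}$ is not short. We claim that the biased word has a law within $O(e^{-K})$ of $\rho\nu$. We also claim that every other word of the round has a law within $O(e^{-K})$ of the stationary law of its class.

If $I_t$ is not short, \eqref{eq:sep} shows that the density of round $t+1$ changes the law of the atom of $\cP(d_t+3D)$ by $O(e^{-K})$. So we may compute with the measure $\rho\,d\lambda/\lambda(I_{t-1})$ on $I_{t-1}$.

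Under normalized Lebesgue measure on $I_{t-1}$, the edges of any one class beyond depth $d_{t-1}+2D$ have a law within $e^{-2K}$ of the stationary one. This is \eqref{eq:mix} with $r=D/2$. Together with the choice of $L$, it proves the claim for the class of the biased word.

For a word of another class that lies within the depths $[d^*-D,d^*+D]$, the claim follows from Lemma~\ref{lem:indep} with $F=\rho/\max\rho$. Any remaining word is separated from the biased word by depth at least $D/2$. For it we apply \eqref{eq:sep}, with the deeper of the two functions as $F$, and then the previous paragraph. This proves the claim.

\emph{The densities.} Collect the rounds into consecutive \emph{cycles}, in which each class has one turn. For each class we play two copies of the game of Section~\ref{sec:game}, one on the odd cycles and one on the even cycles. One step of a game receives the $O(1)$ words of its class assigned to one cycle, with the biased word first. These words are determined after the first round of the next cycle. So they are known before this game has to name its next density. The filtration of a game is the whole history at the beginnings of its cycles.

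The game requires exact conditional laws. As soon as a word is determined, we therefore use fresh randomness to produce a copy of it, and we give the copy to the game. Conditionally on the history at the beginning of its cycle, the copy has exactly the required law and is maximally coupled with the word. This defines the whole process by induction on the rounds. We feed in only the cycles that end before round $t_1$, and afterwards continue each game with artificial words.

There are $O(M)$ rounds and words. By the claim, with probability $1-O(Me^{-K})$ no $I_t$ is short and every copy equals its word. Moreover, Proposition~\ref{prop:game} applies to each game.

\emph{Proof of} (i). We add the estimates for the two games of a class and use Lemma~\ref{lem:dec}. Incomplete words, and the positions at the two ends that were not fed in, contribute $O(K)$. So, with probability $1-o(1)$, the following holds at every point of $I_{t_1}$. For every class and every $f$ as in Lemma~\ref{lem:dec}, the sum of $f-\nu(f)$ over any run of positions with depths in $[M'\log2,M\log2]$ is $o(K^{3/2}(\log K)^6)$.

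Let $\beta$ belong to the class, and let $0\le i<q_\beta$. The point $T_\beta^{nq_\beta+i}x$ is a fixed function $\psi_i$ of the path that starts with edge $n+1$. For a given first edge, $\psi_i$ is increasing in the lexicographic order. So $\one_{[0,y)}\circ\psi_i$ lies between two sums of $O(1)$ functions $f$, whose means differ by $O(B^{-K})=O(M^{-2})$.

The average over $i$ of the images of $\nu$ under $\psi_i$ is absolutely continuous and $T_\beta$-invariant. It therefore equals $\mu_\beta$. Hence $I_{t_1}$ is good with probability $1-o(1)$. If $I_{t_1}$ is not short, then $2^{-M}\le e^{-D}\lambda(I_{t_1})$, and the dyadic interval of $x$ lies in $I_{t_1}$ with probability $1-O(e^{-D})$.

\emph{Proof of} (ii). An atom $I$ of $\cP(d_t)$ is chosen with probability at most $e^{o(K)t}\lambda(I)/\lambda(J')$. Let $t$ be the first round with $e^{-d_t}\le\lambda(A)$, or $t=t_1$ if there is none. Then
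\[
\mathbb P(x\in A)\ll e^{o(K)t}\lambda(A)/\lambda(J),\qquad (t-1)\Delta\le\log(\lambda(J)/\lambda(A)).
\]
Since $\Delta\asymp K\asymp\log M$, this gives (ii).
\end{proof}

\subsection{The Algorithm}

\subsubsection*{Input}
An effective enumeration $\beta_1,\beta_2,\dots$ of the Pisot numbers by their minimal polynomials. Put $M_i=2^{2^i}$ and $\cB_m=\{\beta_1,\dots,\beta_m\}$.

\subsubsection*{First step}
Let $J_0=[0,1/4]$.

\subsubsection*{Step $i$ for $i\ge1$}
Let $m_i$ be the largest $m\le i$ such that $J_{i-1}$ contains a closed dyadic interval of length $2^{-M_i}$ that is good for $(\cB_m,M_{i-1},M_i)$. Let $J_i$ be the leftmost such interval for $m=m_i$.

\subsubsection*{Output}
The unique point $x$ that lies in all $J_i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The value $m=0$ is always admissible, so every step is defined. The density of $\mu_\beta$ is proportional to $\sum_{n\ge0}\beta^{-n}\one_{[0,T_\beta^n1)}$ \cite{Parry}. For Pisot $\beta$ the orbit of $1$ is finite, so this is a step function with computable algebraic values and jumps. Goodness of a dyadic interval is thus a statement about finitely many piecewise linear functions with algebraic coefficients, and it is decidable. Hence $x$ is computable.

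By Proposition~\ref{prop:stage}(i), $m_i\to\infty$. So a given $\beta$ is taken into account in all but finitely many steps. If $2^{M_{i-1}}\le\beta^N<2^{M_i}$, then
\[
ND_N(x,\beta)\le O_\beta(1)+\sum_{l\le i}2^{3l/2}l^6\ll_\beta2^{3i/2}i^6 .
\]
Since $2^i=2\log_2M_{i-1}\ll_\beta\log N$, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}\textup{(a)}]
Let $m_i\to\infty$ and $\varepsilon_i\to0$ so slowly that Proposition~\ref{prop:stage} applies to $\cB_{m_i}$, $\varepsilon_i$ and $M_i$ for all $i>i_0$. Fix $J_{i_0}$. For $i>i_0$, let $J_i\subset J_{i-1}$ be the random dyadic interval of that proposition, conditioned on being good. As above, the limit point satisfies \eqref{eq:main} for all Pisot $\beta$.

Let $M_{i-1}\le n\le M_i$. By (ii), any given string of $n$ initial binary digits has probability at most
\[
2^{-n+o(n)}\prod_{l\le i}2M_l=2^{-n+o(n)}.
\]
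The mass distribution principle gives dimension $1$.
\end{proof}

\section{Lower Estimates}\label{sec:lower}

In this section we prove Theorem~\ref{thm:dim}(b). Its set is a countable union of sets $X$ on which the bound holds with a fixed constant. It suffices to show that each such $X$ has upper box dimension $0$.

Suppose that it does not. Then there are $\alpha>0$ and arbitrarily large $N=2^K$ such that $X$ meets at least $2^{\alpha N}$ half-open dyadic intervals of length $2^{-N}$. Pick one point of $X$ in each of them, and let $x$ be uniformly distributed on these points. Put
\[
Z(n,y)=\#\{0\le l<n:T_2^lx<y\}-ny,
\]
extended with period $1$ in $y$. For $n\le2N$ we have $|Z(n,y)|\le\Gamma$, where
\begin{equation}\label{eq:Gamma}
\Gamma\ll K^{3/2}(\log K)^{-8}.
\end{equation}

\subsection{Entropy forces fluctuations}
Let $r=\lceil(\log K)^2\rceil$, and let $\sigma^2\asymp K/r^3$ be a power of two. Let $j$ run through the positive multiples of $3r$ with $j+3r\le K/2$, and put $k=j+2r$. Fix an integer $0\le n_0<2^{\lfloor K/2\rfloor}$ and a multiple $y_0$ of $1/N$.

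Cut the times $[n_0,n_0+N)$ into \emph{short blocks} of length $2^j$, and into \emph{long blocks} of length $\sigma^22^k\le2^{j+3r}$. Cut the circle into arcs of length $2^{-k}$, starting at $y_0$. For a long block $Q$ and an arc $w$, let $V(Q,w)$ be the number of $l\in Q$ with $T_2^lx\in w$. Let $A_j$ be the average of $\E|V(Q,w)-\sigma^2|$ over the $N/\sigma^2$ pairs $(Q,w)$.

\begin{Lem}\label{lem:ent}
Uniformly in $n_0$ and $y_0$, we have $\sum_jA_j\gg\sigma K/r^2$.
\end{Lem}

\begin{proof}
We write $\Ent$ for entropy in bits, and attach the $(l+1)$-st binary digit of $x$ to time $l$. Let $Nh_j$ be the sum of the entropies of the digit strings on the blocks of length $2^j$. By subadditivity, $h_j$ is non-increasing in $j$, and $\alpha/2\le h_j\le1$.

For a short block $i$, let $V^i_w$ be the number of its points in the arc $w$, and let $V^i=(V^i_w)_w$.

\emph{The counts carry the entropy.} We first show that
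\begin{equation}\label{eq:entV}
\sum_i\Ent(V^i)\gg N.
\end{equation}
Let $\tilde V^i$ be the vector of counts in the dyadic intervals of length $2^{-j-r}$. Given $V^i$, it has at most $2^{u_i}$ possible values, where $u_i$ counts the points of the block in arcs that contain a multiple of $2^{-j-r}$. We have $\sum_iu_i\le2^{j+r}(N2^{-k}+4\Gamma)=o(N)$.

The vector $\tilde V^i$ determines the empirical distribution $p_l$ of the digit words of length $l\le j+r$ that start in the block. We have $\Ent(p_{j+r})\le j$. Each word of length $j$ occurs at most $1+4\Gamma$ times, so $\Ent(p_j)\ge j-O(\log K)$. Hence some $l\in[j,j+r)$ has $\Ent(p_{l+1})-\Ent(p_l)=o(1)$.

Consider the Markov chain of order $l$ with transition probabilities $p_{l+1}/p_l$ and uniform initial digits. To every string of length $2^j+l$ with these statistics it gives probability
\[
2^{-l-2^j(\Ent(p_{l+1})-\Ent(p_l))}=2^{-o(2^j)}.
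\]
So $\tilde V^i$ leaves only $2^{o(2^j)}$ possibilities for the digits of the block. Thus $\sum_i\Ent(V^i)\ge Nh_j-o(N)$, which is \eqref{eq:entV}.

Order the arcs. Let $\pi_w^i$ be the conditional law of $V_w^i$ given $(V_v^i)_{v<w}$, and let $1-q_w^i$ be its largest atom. Since $V^i_w\le1+4\Gamma$,
\[
\Ent(\pi_w^i)\ll q_w^i\log(K/q_w^i)\ll rq_w^i+2^{-3r}.
\]
There are $2^{2r}N$ pairs $(i,w)$. So \eqref{eq:entV} and the chain rule give
\begin{equation}\label{eq:q}
\sum_{i,w}\E q_w^i\gg N/r .
\end{equation}

\emph{One long block and one arc.} Fix $Q$ and $w$, and condition on all $V_v^i$ with $i\subset Q$ and $v<w$. Let $P$ be the conditional law of $(V_w^i)_{i\subset Q}$, and let $P_0=\bigotimes_{i\subset Q}\pi_w^i$. Let $\delta$ be the relative entropy of $P$ with respect to $P_0$, in nats. Put $q=\sum_{i\subset Q}q_w^i$ and $V=\sum_{i\subset Q}V^i_w$. We claim that
\begin{equation}\label{eq:anti}
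\E_P|V-\sigma^2|+\sigma\delta+1\gg q/\sigma .
\end{equation}

Suppose first that $q\ge4\sigma^2$. Since $\pi_w^i$ gives mass at least $q_w^i$ to the positive integers, the entropy inequality yields
\[
\E_PV+\delta\ge-\log\E_{P_0}e^{-V}\ge q/2,
\]
and \eqref{eq:anti} follows. If $q<4\sigma^2$ and $\delta\ge1/10$, then \eqref{eq:anti} is clear.

In the remaining case, $P$ is within $1/4$ of $P_0$ in total variation, by Pinsker's inequality. The Kolmogorov--Rogozin inequality \cite{Rogozin} says that under $P_0$ every atom of $V$ has mass $O(q^{-1/2})$. So $\E_P|V-\sigma^2|+1\gg\sqrt q\ge q/(2\sigma)$. This proves \eqref{eq:anti}.

\emph{The total dependence is small.} By the chain rule, $\sum_w\E\delta$ is the relative entropy of the law of $(V^i)_{i\subset Q}$ with respect to the product of its marginals. Each $V^i$ is a function of the digits of block $i$ and the next $K$ digits. Relative entropy does not increase under maps. Hence
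\[
\sum_{Q,w}\E\delta\le N\big(h_j-h_{j+3r}+K2^{-j}\big).
\]
We average \eqref{eq:anti} over the pairs $(Q,w)$ and use \eqref{eq:q}. This gives
\[
A_j+\sigma^3\big(h_j-h_{j+3r}+K2^{-j}\big)+1\gg\sigma/r .
\]
Now sum over the $\asymp K/r$ values of $j$. The second and third terms contribute $O(\sigma^3+K)=o(\sigma K/r^2)$.
\end{proof}

\subsection{The fluctuations add up}

\begin{proof}[Proof of Theorem~\ref{thm:dim}\textup{(b)}]
Write $\osc=\max-\min$. Let $\Theta(T)$ be the expected oscillation of $Z(\cdot,y)$ on the integers of $[n,n+T]$, averaged over $0\le n<N$ and over the multiples $y$ of $1/N$. For $T\le N$, this function is non-decreasing and at most $2\Gamma$.

Fix $j$. Let $Q=[n,n+\sigma^22^k]$, and let $Q'$ and $Q''$ be its first and last subintervals of length $2^j$. Put $f=Z(\cdot,y)$ and $g=Z(\cdot,y+2^{-k})$, and let $z$ be the increment of $g-f$ across $Q$. Then
\[
\osc_Qf+\osc_Qg\ge\osc_{Q'}f+\osc_{Q''}f+|z|-\osc_{Q'}(g-f)-\osc_{Q''}(g-f).
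\]
For $z\ge0$ this follows by adding
\[
\osc_Qf\ge\max_{Q'}f-\min_{Q''}f\qquad\text{and}\qquad\osc_Qg\ge\max_{Q''}g-\min_{Q'}g .
\]
For $z<0$, exchange $Q'$ and $Q''$.

We average this inequality over $x$, $n$ and $y$. The last two oscillations have average $O(2^{j-k})=o(1)$. The increment $z$ is $V-\sigma^2$ for the long block starting at $n$ and the arc starting at $y$.

If $n_0$ is uniform, the starting point of a random long block has a law within $O(N^{-1/2})$ of the uniform law on $[0,N)$. For uniform $n$, the same is true of the starting point of $Q''$. All quantities involved are $O(\Gamma)$. Hence
\[
2\Theta(2^{j+3r})\ge2\Theta(2^j)+\bar A_j-1,
\]
where $\bar A_j$ is the average of $A_j$ over $n_0$ and $y_0$. Summing over $j$ and using Lemma~\ref{lem:ent}, we obtain
\[
\Gamma\gg\sigma K/r^2\asymp K^{3/2}(\log K)^{-7}.
\]
For large $K$ this contradicts \eqref{eq:Gamma}.
\end{proof}

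\end{document}
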